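# Smooth self-similar solutions of the damped viscoelastic Navier–Stokes system for every homogeneous distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lai, Lin and Wang constructed forward self-similar solutions of the viscoelastic Navier–Stokes system with damping in $\mathbb R^3$ for Hölder continuous data homogeneous of degree $-1$. The best later result allows data in $L^2_{\rm loc}$. We remove the regularity hypothesis altogether. In every dimension $n\ge3$, every divergence-free distribution homogeneous of degree $-1$ is the initial value of uncountably many self-similar solutions that are smooth for $t>0$. In dimension three there is a solution that is continuous up to $t=0$ outside any prescribed conical neighbourhood of the singularities of the datum. We also obtain solutions in the Koch–Tataru space for a class of large $BMO^{-1}$ data containing all previously treated classes.

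## 1. Introduction

Let $n\ge3$ and $\mu,\nu>0$. On $\mathbb R^n\times(0,\infty)$ consider
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\pi=\mu\Delta u+\operatorname{div}(FF^{t}),\\
&\partial_tF+u\cdot\nabla F=\nu\Delta F+\nabla u\,F,\qquad \operatorname{div}u=\operatorname{div}F_j=0,
\end{aligned}\tag{1.1}
$$
where $F_1,\dots,F_n$ are the columns of $F$. A **datum** is a tempered distribution $a=(u_0,F_0)$, homogeneous of degree $-1$, such that $u_0$ and the columns of $F_0$ are divergence free.

### Previous results

For $n=3$, self-similar solutions of (1.1) are known to exist for the following large data:

- data locally Hölder continuous away from the origin, by Lai–Lin–Wang [1], following Jia–Šverák [2];
- data in $L^{3,\infty}$, by C.-C. Lai [3];
- data in $L^2_{\rm loc}$, by Lai–Tsai [4].

More is known for subsystems. Data in $\dot B^{-1+3/q}_{q,\infty}$ are allowed for MHD when $3<q<6$ (Zhang–Zhang [5]), and for Navier–Stokes when $3<q<\infty$ (Albritton–Barker [6], extending Bradshaw–Tsai [7]). Bradshaw and Tsai [8] raise the case of large $BMO^{-1}$ data as a problem needing a new approach, even for Navier–Stokes. In dimensions $n\ge5$, Lai–Zhang–Zheng [9] construct smooth self-similar Navier–Stokes solutions for data of class $C^3$ on the sphere. Their paper also surveys the case $n=4$.

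### The notion of solution

Write $z=(z^0,\dots,z^n)=(u,F_1,\dots,F_n)$. A *field* is an $(n+1)$-tuple of vector fields, and a *tensor* is an $(n+1)$-tuple of matrix fields. Differential operators and the Leray projection $\mathbb P$ act on each entry of a tuple. The operator $D$ multiplies the zeroth entry by $\mu$ and the other entries by $\nu$. Put $(\operatorname{div}R)_i=\partial_lR_{il}$ and $\xi\wedge\eta=\xi\otimes\eta-\eta\otimes\xi$. Define
$$
Q(z)=\Big(u\otimes u-\sum_jF_j\otimes F_j,\ F_1\wedge u,\ \dots,\ F_n\wedge u\Big),
$$
and let $Q(\cdot,\cdot)$ be the associated symmetric bilinear map. Then (1.1) reads $\partial_tz-D\Delta z+\mathbb P\operatorname{div}Q(z)=0$.

The kernel of $K(t)=e^{tD\Delta}\mathbb P\operatorname{div}$ obeys the classical Oseen bounds (see [1, §3.3])
$$
|\partial_t^j\nabla^lK(x,t)|\le C_{j,l}(|x|+\sqrt t)^{-n-1-l-2j}.\tag{1.2}
$$

A **smooth self-similar solution with datum $a$** is a field $z(x,t)=t^{-1/2}Z(x/\sqrt t)$, with bounded divergence-free *profile* $Z$, such that
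$$
z(t)=e^{(t-s)D\Delta}z(s)-\int_s^tK(t-\tau)Q(z(\tau))\,d\tau\qquad(0<s<t)\tag{1.3}
$$
and $z(t)\to a$ in $\mathcal S'(\mathbb R^n)$ as $t\downarrow0$.

By the usual bootstrap for bounded mild solutions, $Z$ is then smooth with all derivatives bounded. Thus $z$ solves (1.1) classically for $t>0$, with pressure $t^{-1}\Pi(x/\sqrt t)$, where $\Pi=(-\Delta)^{-1}\operatorname{div}\operatorname{div}Q^0(Z)\in BMO$.

### New results

Let $\mathbb S$ be the unit sphere, and let $C_0$ denote the continuous functions vanishing at infinity.

**Theorem 1 (all data, all dimensions $n\ge3$).** Let $a=(u_0,F_0)$ be any datum and let $\varepsilon>0$. There are uncountably many smooth self-similar solutions with datum $a$ such that $Z\in C_0$, $\|Z\|_\infty\le\varepsilon$, and the following hold.

**(a)** If $u_0\in W^{-1,q}_{\rm loc}$ for some $q>1$ and $F_0\in L^1_{\rm loc}$, then $z\in L^2_{\rm loc}(\mathbb R^n\times[0,\infty))$ and
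$$
z(t)=e^{tD\Delta}a-\int_0^tK(t-\tau)Q(z(\tau))\,d\tau,\tag{1.4}
$$
where the integral converges absolutely at every point.

**(b)** If $F_0=0$, then $F\equiv0$, so $u$ solves the Navier–Stokes equations.

In particular, every homogeneous $BMO^{-1}$ datum, of any size, has a smooth self-similar mild Navier–Stokes solution. The zero datum has nontrivial ones.

**Theorem 2 (regularity at the initial time).** Let $n=3$ and let $a$ be a datum. Let $\Gamma\subset\mathbb S$ be an open set such that $a|_{\mathbb S}$ is locally Hölder continuous outside a compact subset of $\Gamma$. Put
$$
\mathcal C=\{0\}\cup\{r\omega:\ r>0,\ \omega\in\overline\Gamma\}.
$$
There is a smooth self-similar solution with datum $a$ and $Z\in C_0$ that satisfies (a) and (b) and is continuous on $(\mathbb R^3\setminus\mathcal C)\times[0,\infty)$.

On this set $F$ is locally Hölder continuous, and $u$ is the sum of a locally Hölder continuous field and a continuous field harmonic in $x$. The harmonic term is absent if $\Gamma=\emptyset$.

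The case $\Gamma=\emptyset$ is the main theorem of [1].

For the third result, recall the Koch–Tataru norm [10] in dimension three:
$$
\|z\|_X=\sup_{t>0}\sqrt t\,\|z(t)\|_\infty+\sup_{x,r}\Big(r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)}|z|^2\Big)^{1/2}.
$$
Let $\mathcal V$ be the closure in $BMO^{-1}(\mathbb R^3)$ of the data that are smooth away from the origin.

**Theorem 3 (solutions in the Koch–Tataru space).** Let $n=3$. There is $\delta=\delta(\mu,\nu)>0$ such that every datum $a\in BMO^{-1}$ with $\operatorname{dist}_{BMO^{-1}}(a,\mathcal V)<\delta$ has a smooth self-similar solution $z\in X$ satisfying (1.4). The space $\mathcal V$ contains every datum in $L^2_{\rm loc}$ and every datum in $\dot B^{-1+3/q}_{q,\infty}$, $3<q<\infty$.

For example, Theorem 3 allows $u_0$ and the columns of $F_0$ to be arbitrary multiples of $|x_3|^{-s}|x|^{s-2}(-x_2,x_1,0)$ with $\frac12\le s<1$. This field is not in $L^2_{\rm loc}$. Its heat profile is $O(|x|^{s-1})$, so it lies in the above Besov space for large $q$.

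**Scope.** The solutions of Theorem 1 attain their data in the sense of distributions. We do not claim that they lie in $X$ or satisfy a local energy inequality at $t=0$. So there is no conflict with the small-data uniqueness theorems. We do not decide whether every $BMO^{-1}$ datum has a self-similar solution in $X$.

### Method and credit

A rapidly oscillating wave is quickly damped by diffusion, but during its short life its quadratic stress changes the low frequencies. We use infinitely many waves to cancel both the datum and the initial values of the waves themselves.

This transfer mechanism is that of Bourgain–Pavlović [11], and the use of many small waves at separated frequencies appears in Yoneda [12]. Infinite cascades were built by Coiculescu–Palasek [13], by Cheskidov–Dai–Palasek [14] and, for MHD, by Dai [15]. The preprint [16] constructs Navier–Stokes solutions on the torus that are smooth for $t>0$ and have arbitrary distributional data. None of these solutions is self-similar.

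The new point here is an exactly scale-invariant cascade for the coupled system. Scale invariance forces every wave vector to be orthogonal to $x$. We show that such waves still generate enough stresses to represent every datum. The rank-one decomposition and the concentration of amplitudes are devices from convex integration (cf. [17]). The large-data correction in Lemma 5 adapts the splitting and Galerkin arguments of Bradshaw–Tsai [7, 18].

## 2. Preliminaries

Throughout, $p=n+1$, $\hat x=x/|x|$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $Y$ be the Banach space of divergence-free fields in $L^p\cap C_0$, with norm $\|\cdot\|_p+\|\cdot\|_\infty$. Self-similar fields are denoted by lower-case letters and their profiles by the corresponding capitals. For a tensor $E$ put $\widetilde E(x,t)=t^{-1}E(x/\sqrt t)$.

### Homogeneous distributions

For $d\in\{0,1\}$, distributions $h$ on $\mathbb R^n$ homogeneous of degree $-d$ correspond bijectively to distributions on $\mathbb S$ through
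$$
\langle h,\psi\rangle=\Big\langle h|_{\mathbb S},\int_0^\infty r^{n-1-d}\psi(r\,\cdot)\,dr\Big\rangle;
$$
see [19, §3.2]. Supports of homogeneous objects are taken on $\mathbb S$.

This pairing makes sense whenever $|\nabla^l\psi|\le C_l\langle x\rangle^{-n-1+d-l}$ for all $l$. Cutting $\psi$ off at a large radius shows that integration by parts remains valid.

If $\varphi\in\mathcal S$, then $\mathbb P\varphi=\varphi-\nabla\zeta$ with $|\nabla^l\zeta|\le C_l\langle x\rangle^{1-n-l}$. Hence $\langle\mathbb Pg,\varphi\rangle=\langle g,\mathbb P\varphi\rangle$ defines a datum $\mathbb Pg$ for every distributional field $g$ of degree $-1$. This map is sequentially continuous from $\mathcal D'(\mathbb S)$ to $\mathcal S'$. It fixes every datum and annihilates gradients of functions of degree $0$.

Put
$$
\|g\|_\sharp=\|g\|_{H^{-1}(\mathbb S)}+\|e^{D\Delta}\mathbb Pg\|_Y.
$$
For fields of degree $-1$ we have
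$$
\|g\|_\sharp\le C\|g\|_{L^\infty(\mathbb S)},\qquad g_j\overset{*}{\rightharpoonup}0\text{ in }L^\infty(\mathbb S)\ \Longrightarrow\ \|g_j\|_\sharp\to0.\tag{2.1}
$$
Indeed, $|e^{D\Delta/2}g|\le C\|g\|_{L^\infty(\mathbb S)}\langle x\rangle^{-1}\in L^p$, and $e^{D\Delta/2}\mathbb P$ maps $L^p$ boundedly to $Y$. For a weak-$*$ null sequence, $e^{D\Delta/2}g_j\to0$ pointwise, and hence in $L^p$ by dominated convergence. The embedding $L^\infty(\mathbb S)\subset H^{-1}(\mathbb S)$ is compact.

Call a tensor $R$ of degree $0$ **admissible** if $R^0$ is symmetric and $R^j=\hat x\wedge y_j$ for $j\ge1$, where the $y_j$ are vector distributions on $\mathbb S$. One can always take $y_j=-R^j\hat x$.

**Lemma 4.** Every datum can be written $a=\operatorname{div}R^a$, where $R^a$ is admissible and is continuous on each open subset of $\mathbb S$ on which $a$ is locally Hölder continuous. Under the hypothesis of (a) we may take $R^a\in L^1(\mathbb S)$. If $F_0=0$, the entries of $R^a$ with $j\ge1$ vanish.

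*Proof.* Let $f$ be a divergence-free vector distribution of degree $-1$. Euler's identity gives $\operatorname{div}(f\otimes x)=(n-1)f$, and also $\operatorname{div}(x\otimes f)=f$. Therefore
$$
f=\operatorname{div}\frac{f\otimes x+x\otimes f}{n}=\operatorname{div}\frac{f\wedge x}{n-2}.\tag{2.2}
$$
Use the first formula for $u_0$ and the second for the columns of $F_0$. This proves everything except the integrability of the zeroth entry.

Suppose $u_0\in W^{-1,q}_{\rm loc}$, where we may assume $1<q<\infty$. Then $u_0|_{\mathbb S}\in W^{-1,q}(\mathbb S)$. On functions of degree $1$, the Laplacian acts on the sphere as $\Delta_{\mathbb S}+n-1$. This elliptic operator has a finite-dimensional cokernel consisting of smooth functions. So there is a vector field $\Psi$ of degree $1$, with $\Psi|_{\mathbb S}\in W^{1,q}$, such that $\Delta\Psi-u_0$ is smooth away from $0$. Taking the divergence shows that $\operatorname{div}\Psi$ is smooth away from $0$.

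The symmetric matrix $H=\nabla\Psi+(\nabla\Psi)^t-2(\operatorname{div}\Psi)I$ lies in $L^q(\mathbb S)$, and $\operatorname{div}H=\Delta\Psi-\nabla\operatorname{div}\Psi$. Thus $u_0-\operatorname{div}H$ is divergence free, of degree $-1$, and smooth away from $0$. Apply the first formula of (2.2) to it and add $H$. By Schauder theory, $H$ is continuous where $u_0$ is Hölder continuous. ∎

### The correction lemma

Put $Tf(t)=-\int_0^tK(t-s)f(s)\,ds$, and let $\mathcal TE=T\widetilde E(1)$ be the profile of $T\widetilde E$. Suppose $1<q<\infty$ and $0\le\frac1q-\frac1r<\frac1n$. Then (1.2) and Young's inequality give
$$
\|\mathcal TE\|_r\le C\|E\|_q\int_0^1(1-s)^{-\frac12-\frac n2(\frac1q-\frac1r)}s^{-1+\frac n{2q}}\,ds\le C\|E\|_q.\tag{2.3}
$$
In particular $\mathcal T:L^p\to Y$ is bounded. If $E\in L^p$, then also
$$
T\widetilde E(t)\to0\quad\text{in }\mathcal S'\text{ as }t\downarrow0,\tag{2.4}
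$$
because $|\langle T\widetilde E(t),\varphi\rangle|\le C\|\nabla\varphi\|_{p'}\|E\|_p\,t^{n/(2p)}$.

**Lemma 5.** There is $\varepsilon_*=\varepsilon_*(n,\mu,\nu)>0$ with the following property. Let $\|A\|_\infty\le\varepsilon_*$ and $G\in Y$. The equation
$$
V=G+\mathcal T\big(2Q(A,V)+Q(V)\big)\tag{2.5}
$$
has a solution $V\in Y$ in each of two cases:

1. $\|G\|_Y\le\varepsilon_*$. In this case $\|V\|_Y\le2\|G\|_Y$.
2. $n=3$ and $G$ is arbitrary.

If $A$ and $G$ have only zeroth entries, so does $V$.

*Proof.* Case 1 follows from the contraction principle, since $\|\mathcal TQ(A,V)\|_Y\le C\|A\|_\infty\|V\|_Y$.

In case 2 we have $p=4$. The space $C^\infty_{c,\sigma}$ of divergence-free test fields is dense in $Y$. To see this, use its density among divergence-free $L^p$ fields and then mollify. Write $G=G_1+G_2$ with $\|G_1\|_Y\le\varepsilon_*$ and $G_2\in C^\infty_{c,\sigma}$. Let $V_1$ solve (2.5) with $G_1$, and put $A'=A+V_1$. Then $\|A'\|_\infty\le3\varepsilon_*$, and it remains to solve
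$$
V_2=G_2+\mathcal TH,\qquad H=2Q(A',V_2)+Q(V_2).\tag{2.6}
$$

Let $\mathcal L=-D\Delta-\frac12-\frac12x\cdot\nabla$. We first find a divergence-free $V_2\in H^1$ such that
$$
\langle\mathcal LV_2,\varphi\rangle-\int H:\nabla\varphi=\langle\mathcal LG_2,\varphi\rangle\qquad\text{for all }\varphi\in C^\infty_{c,\sigma}.\tag{2.7}
$$
For $\varphi\in C^\infty_{c,\sigma}$, the function
$$
Q(\varphi):\nabla\varphi=\tfrac12\varphi^0\cdot\nabla|\varphi|^2-\sum_{j\ge1}\varphi^j\cdot\nabla(\varphi^0\cdot\varphi^j)
$$
has integral zero. Also $\langle\mathcal L\varphi,\varphi\rangle=\int D\nabla\varphi:\nabla\varphi+\frac14\|\varphi\|_2^2$. So, for small $\varepsilon_*$,
$$
\langle\mathcal L\varphi,\varphi\rangle-\int\big(2Q(A',\varphi)+Q(\varphi)\big):\nabla\varphi\ge c\|\varphi\|_{H^1}^2.
$$
By Brouwer's theorem, the Galerkin version of (2.7) is solvable in each finite-dimensional subspace of $C^\infty_{c,\sigma}$, with a uniform $H^1$ bound. Take increasing subspaces whose union contains a $C^1$-dense subset of $C^\infty_{c,\sigma}(B_l)$ for every integer $l$. A subsequence of the Galerkin solutions converges weakly in $H^1$ and strongly in $L^2_{\rm loc}$. The limit satisfies (2.7).

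Now $H\in L^2\cap L^3$. By (2.3), $U=V_2-G_2-\mathcal TH$ is a divergence-free $L^2$ field. Since $\mathcal L\mathcal TH=-\mathbb P\operatorname{div}H$, (2.7) gives $\operatorname{curl}\mathcal LU=0$. Thus the curl of $t^{-1/2}U(x/\sqrt t)$ solves the heat equation with diffusion $D$. It belongs to $C([0,\infty);H^{-1})$ and vanishes at $t=0$, because $\|t^{-1/2}U(\cdot/\sqrt t)\|_2=t^{1/4}\|U\|_2$. Hence $\operatorname{curl}U=0$, so $U=0$. This proves (2.6).

By (2.3) with $(q,r)=(3,8)$ we get $V_2\in L^8$. Hence $H\in L^4$ and $V_2\in Y$. Take $V=V_1+V_2$.

For the last assertion, carry out the argument among fields having only a zeroth entry. ∎

## 3. Self-similar waves

A **wave** is a pair $(\phi,\beta)$ with the following properties.

- The phase $\phi$ is a smooth real function of degree $0$ on an open cone in $\mathbb R^n\setminus\{0\}$, and $\kappa:=|\nabla\phi|>0$ there.
- The amplitude $\beta$ is a smooth field of degree $0$ whose support on $\mathbb S$ is a compact subset of that cone.
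- $\beta^0\cdot\nabla\phi=0$, and $\beta^j$ is parallel to $x$ for $j\ge1$.

Since $x\cdot\nabla\phi=0$, every entry of $\beta$ is orthogonal to $\nabla\phi$. Moreover $\phi$ can be used as a local coordinate on $\mathbb S$. Therefore
$$
\Phi(\lambda\phi)\overset{*}{\rightharpoonup}\text{(mean of }\Phi)\quad\text{in }L^\infty(\operatorname{supp}\beta)\text{ as }\lambda\to\infty\tag{3.1}
$$
for each continuous periodic function $\Phi$.

Define the *stress* and the *potential* of the wave by
$$
\sigma(\beta)=\frac12\int_0^\infty Q(e^{-\tau D}\beta)\,d\tau,
$$
$$
P(\beta)=\kappa^{-1}\big(\beta^0\otimes\nabla\phi+\nabla\phi\otimes\beta^0,\ \beta^1\wedge\nabla\phi,\dots,\beta^n\wedge\nabla\phi\big).
$$
Explicitly,
$$
\sigma^0(\beta)=\frac{\beta^0\otimes\beta^0}{4\mu}-\sum_{j\ge1}\frac{\beta^j\otimes\beta^j}{4\nu},\qquad\sigma^j(\beta)=\frac{\beta^j\wedge\beta^0}{2(\mu+\nu)}.
$$
Both tensors are admissible, and
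$$
\sigma(\beta)\nabla\phi=0,\qquad P(\beta)\nabla\phi=\kappa\beta.\tag{3.2}
$$

**Lemma 6.** Let $\Gamma\subset\mathbb S$ be open and nonempty. Let $R$ be a smooth admissible tensor with compact support in $\Gamma$, and let $\delta>0$. There is a nonempty finite family of waves $(\theta_i,\gamma_i)$, with $\gamma_i\not\equiv0$ and $\operatorname{supp}\gamma_i\subset\Gamma$, such that
$$
\sum_i\sigma(\gamma_i)=R+(\rho I,0,\dots,0),\qquad\sum_i|\gamma_i|^2\le C(|R|+\delta).
$$
Here $\rho$ is a smooth scalar of degree $0$, and $C=C(n,\mu,\nu)$. If $R$ has only a zeroth entry, so do all the $\gamma_i$.

*Proof.* We first work near a point $\omega\in\mathbb S$, ignoring supports. Choose an orthonormal basis $(e_i)$ such that none of the vectors $\xi\in\{e_i\}\cup\{e_i\pm e_l:i<l\}$ is parallel to $\omega$. Since $n\ge3$, for each such $\xi$ there are orthonormal $\eta_1,\eta_2\perp\xi$ with $\eta_1\cdot\omega>0$. Then
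$$
\phi_\xi(x)=\frac{\eta_2\cdot x}{\eta_1\cdot x}
$$
is a phase near $\omega$, and $\xi\cdot\nabla\phi_\xi=0$.

Put $h=(|R|^2+\delta^2)^{1/2}$. For $j\ge1$ write $R^j=\sum_ic_{ij}\,\hat x\wedge e_i$ with $c_{ij}=-e_i\cdot R^j\hat x$. For each pair $(i,j)$ take the phase $\phi_{e_i}$ and the amplitude
$$
\beta^0=h^{1/2}e_i,\qquad\beta^j=2(\mu+\nu)h^{-1/2}c_{ij}\,\hat x,
$$
with all other entries zero. The stresses of these waves sum to $R-(H,0,\dots,0)$, where $H$ is smooth and symmetric and $|H|\le C_1h$. Next,
$$
\begin{aligned}
H+2C_1(2n-1)hI={}&\sum_i(2C_1h+H_{ii})\,e_i\otimes e_i\\
&+\sum_{i<l}\sum_\pm\big(2C_1h\pm\tfrac12H_{il}\big)(e_i\pm e_l)\otimes(e_i\pm e_l).
\end{aligned}
$$
Each term has the form $c\,\xi\otimes\xi$ with $c$ smooth and $C_1h\le c\le3C_1h$. It is the stress of the wave with phase $\phi_\xi$ and amplitude $(2\sqrt{\mu c}\,\xi,0,\dots,0)$. This gives the decomposition near $\omega$, with $\rho>0$.

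Cover $\mathbb S$ by finitely many such neighbourhoods, and choose subordinate smooth functions with $\sum_\alpha\chi_\alpha^2=1$. Choose $\chi\in C_c^\infty(\Gamma)$ with $0\le\chi\le1$, $\chi\not\equiv0$ and $\chi=1$ on $\operatorname{supp}R$. Multiply the local amplitudes by $\chi\chi_\alpha$, and discard those that vanish identically. The claim follows because $\sigma$ is quadratic. ∎

For a wave $(\phi,\beta)$ and $N\ge1$ define
$$
\begin{aligned}
\beta_N&=e^{-N^2\kappa^2tD}\beta,\qquad w_N=N\kappa\cos(N\phi)\,\beta_N,\\
\Theta_N&=\sin(N\phi)P(\beta_N)+(1+\cos 2N\phi)\,\sigma(\beta_N),\qquad z_N=\mathbb P\operatorname{div}\Theta_N.
\end{aligned}
$$
On the cone over $\operatorname{supp}\beta$ we have $\kappa\simeq|x|^{-1}$. So $\beta_N$, $w_N$ and $\Theta_N$, extended by zero, are smooth on $\mathbb R^n\times(0,\infty)$. The fields $w_N$ and $z_N$ are self-similar, with profiles $W_N$ and $Z_N$.

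The definitions give
$$
|W_N|\le C|\beta|,\qquad\int_0^\infty|w_N|^2\,dt\le C|\beta|^2,\qquad|\Theta_N|\le C(|\beta|+|\beta|^2),\tag{3.3}
$$
with $C=C(n,\mu,\nu)$ independent of the wave. By (3.2),
$$
\operatorname{div}\Theta_N(0)=\operatorname{div}\big(\sigma(\beta)+\sin(N\phi)P(\beta)\big)+\cos(2N\phi)\operatorname{div}\sigma(\beta).\tag{3.4}
$$

**Lemma 7.** Fix a wave. Then $Z_N\in Y$, and there is a tensor $J_N\in L^p$, supported in the cone over $\operatorname{supp}\beta$, such that
$$
(\partial_t-D\Delta)z_N=\mathbb P\operatorname{div}\widetilde J_N.
$$
This equation also holds in Duhamel form between any two positive times. As $N\to\infty$:

1. $\|Z_N-W_N\|_p+\|Z_N-W_N\|_\infty+\|J_N+Q(Z_N)\|_p\to0$.
2. $Z_N\to0$ locally uniformly, and $\sup_{t\ge t_0}|\Theta_N(x,t)|\to0$ for each $x$ and each $t_0>0$.
3. If $\beta\not\equiv0$, then $N^{-n/p}\|Z_N\|_{L^p(B_N)}$ has a positive limit.

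*Proof.* Constants in this proof may depend on the wave. Let $\Theta'$ and $\Theta''$ be the two summands of $\Theta_N$. Since $\partial_t\sigma(\beta_N)=-\frac12N^2\kappa^2Q(\beta_N)$, we have $\partial_t\Theta''=-Q(w_N)$. The equation therefore holds with
$$
\widetilde J_N=(\partial_t-D\Delta)\Theta'-D\nabla\operatorname{div}\Theta''-Q(w_N).
$$
For fixed $N$, both $\operatorname{div}\Theta_N$ and $\widetilde J_N$ are $O(\langle x\rangle^{-1})$ together with all their derivatives, locally uniformly in $t>0$. This gives $Z_N\in Y$, $J_N\in L^p$ and the Duhamel formula.

By (3.2) and $\partial_tP(\beta_N)=-N^2\kappa^2DP(\beta_N)$,
$$
\begin{aligned}
\operatorname{div}\Theta'-w_N&=\sin(N\phi)\operatorname{div}P(\beta_N),\\
\operatorname{div}\Theta''&=(1+\cos2N\phi)\operatorname{div}\sigma(\beta_N),\\
(\partial_t-D\Delta)\Theta'&=-D\big[N\cos(N\phi)(\Delta\phi+2\nabla\phi\cdot\nabla)+\sin(N\phi)\Delta\big]P(\beta_N).
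\end{aligned}\tag{3.5}
$$
At $t=1$, the tensors $P(\beta_N)$ and $\sigma(\beta_N)$ are fixed functions of $x/N$. Their derivatives of order $l$ are bounded by $C_l|x|^{-l}e^{-2cN^2/|x|^2}$ for some $c>0$. A derivative of an oscillating factor costs $CN/|x|$, and powers of $N/|x|$ are absorbed by the exponential. So at $t=1$ the three expressions in (3.5), and the gradients of the first two, are bounded by $Cm_N$, where
$$
m_N(x)=|x|^{-1}e^{-cN^2/|x|^2},\qquad\|m_N\|_p=CN^{-1+n/p}\to0.
$$

To handle $\mathbb P$, consider the field $w_N'$ with entries
$$
\operatorname{div}\big(\sin(N\phi)\,\kappa^{-1}\beta_N^j\wedge\nabla\phi\big),\qquad0\le j\le n.
$$
It is divergence free, and the same calculation gives $\|W_N'-W_N\|_{W^{1,p}}\to0$. We have
$$
Z_N-W_N'=\mathbb P\big(\operatorname{div}\Theta_N(1)-W_N'\big),
$$
and $\mathbb P$ is bounded on $W^{1,p}\subset C_0$. Hence $Z_N-W_N\to0$ in $L^p\cap L^\infty$. Finally,
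$$
J_N+Q(Z_N)=O(m_N)+Q(Z_N+W_N,Z_N-W_N)\to0\quad\text{in }L^p.
$$
This proves assertion 1.

Assertion 2 follows from assertion 1 and the exponential factor in $\beta_N$. Assertion 3 follows from assertion 1, (3.1) and the identity
$$
W_N(Ny)=\kappa(y)\cos(N\phi(y))\,e^{-\kappa(y)^2D}\beta(y).\qquad∎
$$

## 4. The cascade

**Proposition 8.** Let $\Gamma\subset\mathbb S$ be open and nonempty, and let $\mathcal C$ be the closed cone over $\overline\Gamma$. Let $R$ be an admissible distribution with compact support in $\Gamma$. Let $0<\varepsilon<1$, and let $Z^{(1)},Z^{(2)},\dots$ be any fields in $C_0$.

There are a divergence-free self-similar field $z^*=(u^*,F^*)$ with $Z^*\in C_0$, a tensor $E\in L^p$, and a field $g$ of degree $-1$ with the following properties.

1. $\|Z^*\|_\infty+\|E\|_p+\|g\|_\sharp\le C(n,\mu,\nu)\,\varepsilon$.
2. $z^*$ satisfies (1.3) with $Q(z^*)-\widetilde E$ in place of $Q(z)$.
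3. $z^*(t)\to\mathbb P(\operatorname{div}R+g)$ in $\mathcal S'$ as $t\downarrow0$.
4. Outside $\mathcal C$ we have $E=Q(Z^*)$, $\Delta u^*=0$ and $F^*=0$.
5. $Z^*-Z^{(i)}\notin L^p$ for every $i$.
6. If $R\in L^1(\mathbb S)$, then $z^*\in L^2(B_1\times(0,1))$.

If $R$ has only a zeroth entry, so do $z^*$, $E$ and $g$.

*Proof.* Mollify $R^0$ and the vectors $y_j=-R^j\hat x$ on $\mathbb S$, and take successive differences. This gives $R=\sum_{m\ge1}R_m$ in $\mathcal D'(\mathbb S)$, where each $R_m$ is smooth, admissible and compactly supported in $\Gamma$. If $R\in L^1(\mathbb S)$, we arrange that $\sum_m\|R_m\|_{L^1(\mathbb S)}<\infty$. Put
$$
\varepsilon_m=2^{-m}\varepsilon,\qquad[\Theta]=\int_{\mathbb R^n}|\Theta(x)|\langle x\rangle^{-n-1}dx.
$$

We build a list of waves $(\phi_k,\beta_k)$ with frequencies $N_k$, adding finitely many at each stage. Stage $m$ starts from a smooth admissible tensor $L_{m-1}$, compactly supported in $\Gamma$, with $\|L_{m-1}\|_{L^1(\mathbb S)}\le2^{1-m}$. Initially $L_0=0$.

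**Step 1: the amplitudes of stage $m$.** Apply Lemma 6 to $R_m-L_{m-1}$ with $\delta=2^{-m}$. We obtain finitely many waves $(\theta_i,\gamma_i)$ with
$$
\begin{gathered}
\mathbb P\operatorname{div}\sum_i\sigma(\gamma_i)=\mathbb P\operatorname{div}(R_m-L_{m-1}),\\
\sum_i\|\gamma_i\|_{L^2(\mathbb S)}^2\le C\big(\|R_m\|_{L^1(\mathbb S)}+2^{-m}\big).
\end{gathered}\tag{4.1}
$$

We next concentrate these amplitudes. Let $\psi$ be a smooth periodic function such that $\psi^2$ has mean $1$, and put $\gamma_i'=\psi(\lambda\theta_i)\gamma_i$. By (3.2),
$$
\operatorname{div}\sum_i\sigma(\gamma_i')=\operatorname{div}\sum_i\sigma(\gamma_i)+g_m',\qquad g_m'=\sum_i\big(\psi^2(\lambda\theta_i)-1\big)\operatorname{div}\sigma(\gamma_i).\tag{4.2}
$$
First choose $\psi$ so that the mean of $|\psi|$ is sufficiently small, and then choose $\lambda$ sufficiently large. By (3.1) and (2.1) we obtain
$$
\begin{gathered}
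0<\|\gamma_i'\|_{L^2(\mathbb S)}\le2\|\gamma_i\|_{L^2(\mathbb S)},\qquad\|g_m'\|_\sharp\le\varepsilon_m,\\
\sum_i\|P(\gamma_i')\|_{L^1(\mathbb S)}\le2^{-m-1}.
\end{gathered}\tag{4.3}
$$

Finally, choose an integer $M$ so large that
$$
M^{-1/2}\max_i\|\gamma_i'\|_\infty\le\varepsilon_m,\qquad M^{-1}\sum_i\|\sigma(\gamma_i')\|_{L^1(\mathbb S)}\le2^{-m}.\tag{4.4}
$$
Call the finite sequence $(\theta_i,M^{-1/2}\gamma_i')_i$ a *block*. Append $M$ consecutive copies of this block to the list.

**Step 2: the frequencies of stage $m$.** We choose the frequencies in the order of the list, together with radii $r_k$ and times $t_k$. Start with $r_0=t_0=1$.

From now on $z_k,w_k,\Theta_k,J_k$ denote the objects of Section 3 for the wave $(\phi_k,\beta_k)$ at frequency $N_k$. Subscripts $<k$ and $\le k$ denote partial sums. Put
$$
E_k=J_k+Q(Z_k)+2Q(Z_{<k},Z_k),\qquad g_k=\cos(2N_k\phi_k)\operatorname{div}\sigma(\beta_k).
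$$
Choose $N_k$ so large that the following hold.

- **(F1)** The $L^p$ and $L^\infty$ norms of $Z_k-W_k$ on $\mathbb R^n$, and of $Z_k$ on $B_{r_{k-1}}$, are at most $\varepsilon_k$.
- **(F2)** $\|E_k\|_p+\|g_k\|_\sharp\le\varepsilon_k$.
- **(F3)** $[\Theta_k(t)]\le2^{-k}$ for all $t\ge t_{k-1}$.
- **(F4)** $\big|\int_0^1\int_{B_1}w_k\cdot w_{<k}\big|\le2^{-k}$.
- **(F5)** $\|Z_{\le k}-Z^{(i)}\|_{L^p(B_{N_k})}\ge k$ for all $i\le k$.
- **(F6)** If wave $k$ is a copy of the $i$th wave of the block, then for every earlier copy $l$ of that wave in this stage,
$$
\Big|\int_{\mathbb S}\sin(N_k\theta_i)\sin(N_l\theta_i)\,|P(\gamma_i')|\Big|\le M^{-1}\|P(\gamma_i')\|_{L^1(\mathbb S)}.
$$

Each condition holds for all sufficiently large $N_k$, because everything else in it has already been fixed:

- (F1) follows from Lemma 7.
- For (F2), use Lemma 7, (2.1) and (3.1). The cross term tends to zero by dominated convergence, since $Z_{<k}\in L^p$ while $Z_k$ stays bounded and tends to zero pointwise.
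- (F3) follows from Lemma 7, (3.3) and dominated convergence.
- For (F4), $w_k$ is bounded in $L^2(B_1\times(0,1))$ by (3.3) and tends to zero pointwise. Hence it tends to zero weakly.
- (F5) follows from assertion 3 of Lemma 7, since a fixed $C_0$ function has $L^p(B_N)$ norm $o(N^{n/p})$.
- (F6) follows from (3.1).

After choosing $N_k$, choose $r_k\ge\max(N_k,2r_{k-1})$ and $0<t_k\le t_{k-1}/2$ such that
$$
|Z_k|\le\varepsilon_k\ \text{ outside }B_{r_k},\qquad\sum_{l\le k}[\Theta_l(t)-\Theta_l(0)]\le2^{-k}\ \text{ for }0<t\le t_k.\tag{4.5}
$$
This is possible because $Z_k\in C_0$ and by dominated convergence.

**Step 3: closing the induction.** Define
$$
L_m=\sum_{k\text{ in stage }m}\sin(N_k\phi_k)P(\beta_k).
$$
This tensor is smooth, admissible and compactly supported in $\Gamma$. Let $\Lambda$ be any set of copies of the $i$th wave of the block. Since $|\Lambda|\le M$, (F6) gives
$$
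\int_{\mathbb S}\Big|M^{-1/2}\sum_{k\in\Lambda}\sin(N_k\theta_i)\Big|^2|P(\gamma_i')|\le2\|P(\gamma_i')\|_{L^1(\mathbb S)}.
$$
By Cauchy–Schwarz, the corresponding part of $L_m$ has $L^1(\mathbb S)$ norm at most $\sqrt2\,\|P(\gamma_i')\|_{L^1(\mathbb S)}$. Summing over $i$ and using (4.3), we find that
$$
\text{every subsum of the sum defining }L_m\text{ has }L^1(\mathbb S)\text{ norm at most }2^{-m}.\tag{4.6}
$$
In particular the induction continues. By (4.4), $\|\beta_k\|_\infty\le\varepsilon$ and $\|\beta_k\|_\infty\to0$.

**Step 4: the limit.** Set
$$
Z^*=\sum_kZ_k,\qquad E=\sum_kE_k,\qquad g=\sum_kg_k+\sum_mg_m'.
$$
The last two expressions converge absolutely in $L^p$ and in $\|\cdot\|_\sharp$, respectively.

By (F1) and (4.5), $|Z_k|\le\varepsilon_k$ outside the annulus $B_{r_k}\setminus B_{r_{k-1}}$. These annuli are disjoint. Also $\|Z_k\|_\infty\le C\|\beta_k\|_\infty+\varepsilon_k$ by (3.3). Hence
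$$
\Big\|\sum_{k\ge l}|Z_k|\Big\|_\infty\le C\sup_{k\ge l}\|\beta_k\|_\infty+\sum_{k\ge l}\varepsilon_k.
$$
So the series for $Z^*$ converges uniformly, $Z^*\in C_0$, and property 1 holds.

We have $E_{\le k}=Q(Z_{\le k})+J_{\le k}$. By Lemma 7, $z_{\le k}$ satisfies (1.3) with the tensor $Q(z_{\le k})-\widetilde E_{\le k}$. Letting $k\to\infty$ gives property 2.

Outside $\mathcal C$, both $J_k$ and $\Theta_k$ vanish. So $E=Q(Z^*)$ there. The field $z_k$ is divergence free and curl free there, hence harmonic. For $j\ge1$ the matrix $\Theta_k^j$ is antisymmetric, so $z_k^j=\operatorname{div}\Theta_k^j$, which vanishes outside $\mathcal C$. This proves property 4.

By (F5) and (F1), $\|Z^*-Z^{(i)}\|_{L^p(B_{N_k})}\ge k-1$ for $k\ge i$. This proves property 5.

**Step 5: the initial value.** By (3.4), (4.1) and (4.2), the waves of stage $m$ satisfy
$$
\sum_{k\text{ in stage }m}\mathbb P\operatorname{div}\Theta_k(0)=\mathbb P\operatorname{div}(R_m-L_{m-1}+L_m)+\mathbb P\Big(g_m'+\sum_{k\text{ in stage }m}g_k\Big).
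$$
The tensors $L_m$ telescope when the stages are summed.

Now let $k$ belong to stage $m$, and suppose that exactly $\vartheta M$ blocks of this stage are complete at index $k$. Thus $0\le\vartheta\le1$. We get
$$
\begin{aligned}
\sum_{l\le k}\mathbb P\operatorname{div}\Theta_l(0)={}&\mathbb P\operatorname{div}\Big(\sum_{j<m}R_j+\vartheta R_m+(1-\vartheta)L_{m-1}+H_k\Big)\\
&+\mathbb P\Big(g_{\le k}+\sum_{j<m}g_j'+\vartheta g_m'\Big).
\end{aligned}
$$
Here $H_k$ consists of the stresses of one incomplete block and a subsum of $L_m$. By (4.4) and (4.6), $\|H_k\|_{L^1(\mathbb S)}\le2^{1-m}$. Since $R_m\to0$ in $\mathcal D'(\mathbb S)$, it follows that
$$
\sum_{l\le k}\mathbb P\operatorname{div}\Theta_l(0)\longrightarrow\mathbb P(\operatorname{div}R+g)\quad\text{in }\mathcal S'\text{ as }k\to\infty.\tag{4.7}
$$

For $\varphi\in\mathcal S$ we have $|\nabla\mathbb P\varphi|\le C_\varphi\langle x\rangle^{-n-1}$. Let $t_k\le t\le t_{k-1}$. Use (4.5) for $l<k$, (3.3) for $l=k$, and (F3) for $l>k$. This gives
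$$
\begin{aligned}
\Big|\Big\langle z^*(t)-\sum_{l<k}\mathbb P\operatorname{div}\Theta_l(0),\varphi\Big\rangle\Big|
&\le C_\varphi\Big(\sum_{l<k}[\Theta_l(t)-\Theta_l(0)]+\sum_{l\ge k}[\Theta_l(t)]\Big)\\
&\le C_\varphi'\big(2^{-k}+\|\beta_k\|_\infty\big).
\end{aligned}
$$
The right side tends to zero. Together with (4.7), this proves property 3.

**Step 6: square integrability.** Suppose $R\in L^1(\mathbb S)$. By (4.1) and (4.3),
$$
\sum_k\|\beta_k\|_{L^2(\mathbb S)}^2\le C\sum_m\big(\|R_m\|_{L^1(\mathbb S)}+2^{-m}\big)<\infty.
$$
By (3.3) and (F4), the sums $w_{\le k}$ are therefore bounded in $L^2(B_1\times(0,1))$. Every self-similar field $v$ satisfies
$$
\int_0^1\!\!\int_{B_1}|v|^2\le C\|V\|_p^2\int_0^1t^{-1+n/p}dt\le C\|V\|_p^2.\tag{4.8}
$$
Apply this to $z_{\le k}-w_{\le k}$, using (F1). Fatou's lemma then gives property 6.

The final assertion of the proposition follows by induction from the final assertion of Lemma 6. ∎

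## 5. Proofs of Theorems 1 and 2

### Existence

For Theorem 1 take $\Gamma=\mathbb S$ and $\chi=1$. For Theorem 2 choose $\chi\in C_c^\infty(\Gamma)$ equal to $1$ near the compact set in the hypothesis. Extend $\chi$ with degree $0$.

Let $R^a$ be given by Lemma 4. Apply Proposition 8 to $R=\chi R^a$, with $\varepsilon$ small. If $\Gamma=\emptyset$, take instead $\chi=0$, $z^*=0$, $E=0$ and $g=0$.

The part of the datum not attained by $z^*$ is
$$
b=a-\mathbb P(\operatorname{div}R+g)=\mathbb P(h-g),\qquad h=(1-\chi)a-R^a\nabla\chi.
$$
In Theorem 1 we have $h=0$. In Theorem 2, $h$ is bounded on $\mathbb S$. By (2.1) and (2.3),
$$
G:=e^{D\Delta}b+\mathcal TE\in Y,
$$
and in Theorem 1 we have $\|G\|_Y\le C\varepsilon$.

Lemma 5 with $A=Z^*$ now gives $V\in Y$ such that
$$
v(t)=e^{tD\Delta}b+Tf(t),\qquad f=\widetilde E+2Q(z^*,v)+Q(v).\tag{5.1}
$$
Note that $f(\cdot,1)\in L^p$. Put $z=z^*+v$, so that $Z\in C_0$.

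Since $Q(z^*)-\widetilde E+f=Q(z)$, property 2 shows that $z$ satisfies (1.3). By property 3 and (2.4), $z(t)\to a$ in $\mathcal S'$. So $z$ is a smooth self-similar solution with datum $a$. In Theorem 1 we have $\|Z\|_\infty\le C\varepsilon$, which is as small as we wish.

### Assertions (a) and (b)

Assertion (b) follows from the final assertions of Lemma 4, Proposition 8 and Lemma 5.

Under the hypothesis of (a) we have $R\in L^1(\mathbb S)$. Property 6 and (4.8) give $z\in L^2(B_1\times(0,1))$. By scaling,
$$
\int_0^{r^2}\!\!\int_{B_r}|z|^2=Cr^n\qquad\text{for all }r>0.
$$
Hence $z\in L^2_{\rm loc}(\mathbb R^n\times[0,\infty))$, and $\int_0^t\int|z|^2\langle x\rangle^{-n-1}<\infty$ for every $t$. By (1.2) and the boundedness of $z$ on $[t/2,t]$, the integral in (1.4) converges absolutely.

Now let $s\downarrow0$ in (1.3). Since $z(s)\to a$ in $\mathcal S'$, the Banach–Steinhaus theorem gives $e^{(t-s)D\Delta}z(s)\to e^{tD\Delta}a$ pointwise. This proves (1.4).

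### Uncountability

Suppose that only countably many solutions had the properties listed in Theorem 1. Include all their profiles among the fields $Z^{(i)}$ of Proposition 8. The solution just constructed satisfies $Z-Z^*\in L^p$. By property 5, $Z\ne Z^{(i)}$ for every $i$. This contradiction completes the proof of Theorem 1. ∎

### Regularity at $t=0$

Now $n=3$ and $p=4$. Put $\Omega=\mathbb R^3\setminus\mathcal C$, and write
$$
z=\ell+Tf,\qquad\ell=z^*+e^{tD\Delta}b.
$$

In $\Omega$ the fields $z^*(t)$ are harmonic and converge as distributions when $t\downarrow0$. By the mean value property they converge locally uniformly to a harmonic field $z^*(0)$. Hence $b=a-z^*(0)$ is locally Hölder continuous in $\Omega$. Its heat flow is therefore locally Hölder continuous on $\Omega\times[0,\infty)$. Also $F^*=0$ in $\Omega$.

It remains to prove that $Tf$ is locally Hölder continuous on $\Omega\times[0,\infty)$. By scaling and property 4,
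$$
\|f(s)\|_4=Cs^{-5/8},\qquad f=Q(z)\ \text{ in }\Omega\times(0,\infty).\tag{5.2}
$$

We first show that $z$ is locally bounded on $\Omega\times[0,\infty)$. Let $B\Subset\Omega$ be a ball and let $\eta\in C_c^\infty(B)$. Then $y=\eta z$ satisfies
$$
y=y_0+\mathcal Ay,\qquad\mathcal Ay:=TQ(\mathbf 1_Bz,y),\qquad y_0:=\eta\ell+\eta Tf-T(\eta f).
$$
By (1.2), the kernel of the commutator $\eta T-T\eta$ is bounded by $C(|x-x'|+\sqrt{t-s})^{-3}$. Its $L^{4/3}$ norm in $x'$ is at most $C(t-s)^{-3/8}$. Thus
$$
\|(\eta Tf-T(\eta f))(t)\|_\infty\le C\int_0^t(t-s)^{-3/8}s^{-5/8}ds=C'.
$$
So $y_0$ is bounded for $t\le1$.

Since $Z\in C_0$ and $0\notin\overline B$, for each $\delta>0$ there is $t_*\in(0,1)$ such that $|z|\le\delta t^{-1/2}$ on $B\times(0,t_*)$. By (1.2), $\mathcal A$ then has norm at most $C\delta$ for each of the two norms
$$
\sup_{0<t<t_*}\|y(t)\|_\infty,\qquad\sup_{0<t<t_*}t^{1/8}\|y(t)\|_4.
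$$
Fix $\delta$ with $C\delta<1$. The second norm of $y=\eta z^*+\eta v$ is finite, because $z^*$ is bounded on $B\times(0,1)$ and $V\in L^4$. Hence $y=\sum_{j\ge0}\mathcal A^jy_0$. This series also converges in the first norm, so $y$ is bounded.

Now take balls $B'\Subset B\Subset\Omega$, and split $Tf=T(\mathbf 1_Bf)+T(\mathbf 1_{B^c}f)$. We have just shown that $\mathbf 1_Bf$ is bounded. By (1.2), the first term is therefore Hölder continuous on $\mathbb R^3\times[0,1]$.

For the second term the kernel is nonsingular when $x\in B'$. By (1.2) and (5.2), on $B'\times(0,1]$ this term and its gradient are $O(t^{3/8})$, and its time derivative is $O(t^{-5/8})$. So it is Hölder continuous on $B'\times[0,1]$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

We use two results of Koch and Tataru [10].

- The norm $\|a\|_{BMO^{-1}}$ is equivalent to $\|e^{t\Delta}a\|_X$, and also to the second term of that norm alone.
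- The bilinear estimate $\big\|\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}(y\otimes y')\,ds\big\|_X\le C\|y\|_X\|y'\|_X$ holds.

Rescaling time by a constant gives an equivalent norm on $X$. So both statements hold with diffusion coefficient $\mu$ or $\nu$.

Write $a=a_1+a_2$, where $a_2$ is a datum smooth away from $0$ and $\|a_1\|_{BMO^{-1}}<\delta$. For small $\delta$, Picard iteration gives a solution $z^*$ of (1.4) with datum $a_1$ and $\|z^*\|_X\le C\delta\le\varepsilon_*$. It is self-similar because every iterate is.

Apply case 2 of Lemma 5 with $A=Z^*$ and $G=e^{D\Delta}a_2\in Y$. Then $z=z^*+v$ satisfies (1.4), and hence (1.3). We have $v\in X$, because $V\in L^\infty$ and
$$
r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)}|v|^2\le Cr^{-3/2}\|V\|_4^2\int_0^{r^2}t^{-1/4}dt\le C\|V\|_4^2.
$$
For $\varphi\in\mathcal S$, the pairing of $\varphi$ with the Duhamel term in (1.4) is bounded by $C_\varphi\int_0^t\int|z|^2\langle x\rangle^{-4}$ when $t\le1$. This tends to zero with $t$, since $z\in X$. So $z(t)\to a$ in $\mathcal S'$.

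It remains to prove the inclusions in $\mathcal V$. On data, the norm $\|e^\Delta a\|_q$ is equivalent to the $\dot B^{-1+3/q}_{q,\infty}$ norm. It controls the $BMO^{-1}$ norm by Hölder's inequality, as in the last display. The norm $\|a\|_{L^2(\mathbb S)}$ also controls the $BMO^{-1}$ norm. Indeed,
$$
\int_{B(x,r)}|a|^2\le2r\|a\|_{L^2(\mathbb S)}^2\qquad\text{for all }x\text{ and }r,
$$
and the heat flow preserves this bound.

Let $\rho_j$ be a smooth approximate identity on $SO(3)$, and put
$$
a_j(x)=\int_{SO(3)}\rho_j(O)\,O^ta(Ox)\,dO,
$$
where $O^t$ acts on each entry of $a$. Each $a_j$ is a datum that is smooth away from $0$. Rotations act continuously on $L^2(\mathbb S)$ and on $L^q(\mathbb R^3)$, and they commute with $e^\Delta$. Hence $a_j\to a$ in whichever of the two norms is finite for $a$. It follows that $a\in\mathcal V$. ∎

## References

1. B. Lai, J. Lin, C. Wang, *Forward self-similar solutions to the viscoelastic Navier–Stokes equation with damping*, SIAM J. Math. Anal. 49 (2017); arXiv:1601.07478.
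2. H. Jia, V. Šverák, *Local-in-space estimates near initial time for weak solutions of the Navier–Stokes equations and forward self-similar solutions*, Invent. Math. 196 (2014).
3. C.-C. Lai, *Forward discretely self-similar solutions of the MHD equations and the viscoelastic Navier–Stokes equations with damping*, J. Math. Fluid Mech. 21 (2019); arXiv:1902.10771.
4. C.-C. Lai, T.-P. Tsai, *Discretely self-similar solutions to coupled fluid systems with locally $L^2$ data*, arXiv:2611.32897.
5. J. Zhang, T. Zhang, *Global existence of discretely self-similar solutions to the generalized MHD system in Besov space*, J. Math. Phys. 60 (2019).
6. D. Albritton, T. Barker, *Global weak Besov solutions of the Navier–Stokes equations and applications*, Arch. Ration. Mech. Anal. 232 (2019); arXiv:1802.03164.
7. Z. Bradshaw, T.-P. Tsai, *Discretely self-similar solutions to the Navier–Stokes equations with Besov space data*, arXiv:1703.03480.
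8. Z. Bradshaw, T.-P. Tsai, *Self-similar solutions to the Navier–Stokes equations: a survey of recent results*, arXiv:1802.00038.
9. B. Lai, R. Zhang, X. Zheng, *Smooth forward self-similar solutions of the incompressible Navier–Stokes equations in high dimensions*, arXiv:2611.22463.
10. H. Koch, D. Tataru, *Well-posedness for the Navier–Stokes equations*, Adv. Math. 157 (2001).
11. J. Bourgain, N. Pavlović, *Ill-posedness of the Navier–Stokes equations in a critical space in 3D*, J. Funct. Anal. 255 (2008).
12. T. Yoneda, *Ill-posedness of the 3D Navier–Stokes equations in a generalized Besov space near $BMO^{-1}$*, J. Funct. Anal. 258 (2010).
13. M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, arXiv:2503.14699.
14. A. Cheskidov, M. Dai, S. Palasek, *Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier–Stokes equations*, arXiv:2511.09556.
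15. M. Dai, *Instantaneous blowup and non-uniqueness of smooth solutions of MHD*, arXiv:2604.08684.
16. *Global existence of smooth solutions to the Navier–Stokes equations for initial data with infinite energy*, preprint, arXiv:2610.18797.
17. S. Modena, L. Székelyhidi Jr., *Non-uniqueness for the transport equation with Sobolev vector fields*, Ann. PDE 4 (2018).
18. Z. Bradshaw, T.-P. Tsai, *Forward discretely self-similar solutions of the Navier–Stokes equations II*, Ann. Henri Poincaré 18 (2017).
19. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
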